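\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\R}{\mathbb R}
\newcommand{\cN}{\mathcal N}
\newcommand{\cX}{\mathcal X}
\newcommand{\cD}{\mathcal D}
\newcommand{\cC}{\mathcal C}
\newcommand{\cE}{\mathcal E}
\newcommand{\cM}{\mathcal M}
\newcommand{\bu}{\mathbf u}
\newcommand{\bv}{\mathbf v}
\newcommand{\bw}{\mathbf w}
\newcommand{\bG}{\mathbf G}
\DeclareMathOperator{\sech}{sech}

\title[Collision of a large and a small soliton]{The Sharp Defect in the Collision of a Large and a Small Soliton for the Quartic gKdV Equation}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
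For the equation
\[
\partial_tu+\partial_x(\partial_x^2u+u^4)=0
\]
we study the solution that is a pure sum of two solitons of speeds $1$ and $c\ll1$ as $t\to-\infty$. Martel and Merle proved that this collision is inelastic. Their upper and lower bounds on the defect differ by a factor $c^{-1/2}$, and its true size was left open. We determine the defect to leading order. It is the Airy wave with datum $d\,c^{7/6}W(\sqrt c\,x)$, up to a relative error $O(c^{1/6})$, where $d>0$ is explicit and $W$ does not depend on $c$. As a consequence, the large soliton gains a speed of exact order $c^{17/6}$, with an explicit constant, and the small one loses a fraction of its speed of exact order $c^{5/3}$.

The proof adapts the soliton-by-soliton description of a multi-soliton flow used by Chen and Moutinho for the Schr\"odinger equation. We compute the wave transmitted by the large soliton and then feed it into the small one, estimating each soliton at its own scale.
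\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Background}
Our subject is the quartic generalized Korteweg--de Vries equation
\begin{equation}\label{gkdv}
\cN(u):=\partial_tu+\partial_x(\partial_x^2u+u^4)=0,\qquad t,x\in\R .
\end{equation}
Real solutions with data in $H^1$ are global \cite{KPV}. They conserve $\int u^2$ and $E(u)=\int(\frac12u_x^2-\frac15u^5)$. For each $\gamma>0$ there is a soliton $Q_\gamma(x-\gamma t)$, where
\[
Q_\gamma(x)=\gamma^{1/3}Q(\sqrt\gamma\,x),\qquad Q(x)=(\tfrac52)^{1/3}\sech^{2/3}(\tfrac32x),\qquad Q''+Q^4=Q .
\]
The equation is not integrable, and it is the standard model for inelastic soliton collisions. For $0<c<1$, Martel \cite{Ma05} proved that there is exactly one solution $U$ with
\begin{equation}\label{defU}
\lim_{t\to-\infty}\norm{U(t)-V_0(t)}_{H^1}=0,\qquad V_0(t,x):=Q(x-t)+Q_c(x-ct).
\end{equation}
Every pure incoming two-soliton has this form after scaling and translation.

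Martel and Merle \cite{MM11} described $U$ for small $c$. Both solitons survive: there are $c_j^+$ and $x_j^+$ such that the \emph{defect}
\begin{equation}\label{defect}
w(t,x):=U(t,x)-Q_{c_1^+}(x-c_1^+t-x_1^+)-Q_{c_2^+}(x-c_2^+t-x_2^+)
\end{equation}
tends to zero near them as $t\to+\infty$. Moreover, by \cite[Theorem 1.1]{MM11}, for large $t$,
\begin{gather}
c^{17/12}\lesssim\norm{\partial_xw(t)}_{L^2}+\sqrt c\,\norm{w(t)}_{L^2}\lesssim c^{11/12},\label{MM1}\\
c^{17/6}\lesssim c_1^+-1\lesssim c^{11/6},\qquad c^{8/3}\lesssim1-c_2^+/c\lesssim c^{1/3}.\label{MM2}
\end{gather}
Thus the collision is inelastic, but none of the three quantities is determined, even up to a power of $c$. This gap is recorded as an open question in the comments on the main theorems of \cite{MM11b}. The present paper closes it.

We mention some related work. Collisions in the same regime for other nonlinearities are studied in \cite{MM09,Mu}, and the different regime of nearly equal speeds in \cite{Mi03,MM11b}. Asymptotic stability near the solitons goes back to \cite{PW,MM01,MMT}. On the whole line, Tao \cite{Tao} and Koch and Marzuola \cite{KM} proved scattering of small perturbations of one soliton of \eqref{gkdv}. To our knowledge, \eqref{MM1} and \eqref{MM2} are the best bounds available.

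The difficulty comes from the two scales. The collision leaves an error of size $c^{11/12}$ in $L^2$ and of width $c^{-1/2}$. A stability estimate that measures both solitons in one norm does not see that this error is a long wave lying far behind the large soliton. It therefore loses powers of $c$.

We take our remedy from the work of Chen and Moutinho \cite{CM} on multi-solitons of the one-dimensional Schr\"odinger equation. They assemble the flow near several moving solitons from one-soliton scattering problems, with the wave on the far side of one soliton serving as the input for the next. They then measure decay in norms attached to each moving center. We use a nonlinear version of this scheme. It is especially effective for \eqref{gkdv}, because radiation travels to the left and solitons to the right. The large soliton meets only the known wave $Q_c(x-ct)$, and nothing that it emits comes back. The chain therefore has two links, and each can be treated at its own scale.

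\subsection{Main results}
\subsubsection{Some notations}
Let $S(t)=e^{-t\partial_x^3}$ and $\cX=H^1\cap\dot H^{-1/6}$. Set
\begin{equation}\label{defd}
I_1=\int Q,\qquad I_2=\int Q^2,\qquad d=\frac{I_2}{9}+\frac{5I_1}{I_2}+\frac{I_1^3}{9I_2^2}>0 .
\end{equation}
Let $L=-\partial_x^2+1-4Q^3$ and $f=(Q^2)'$. The linearization of \eqref{gkdv} at $Q$, in the moving frame, is $\partial_tg=\partial_xLg$. We show in Lemma \ref{lemW} that there are $b_0\in\R$ and $W\in H^\infty\cap\cX$ such that
\begin{equation}\label{defW}
\lim_{t\to+\infty}\norm{e^{t\partial_xL}f-b_0Q'-(S(t)W)(\cdot+t)}_{H^1}=0,\qquad
\norm{W}_{L^2}^2+\norm{W'}_{L^2}^2=\frac{108}{187}I_1 .
\end{equation}
So $W\ne0$ is the radiation that the soliton $Q$ sheds when it is perturbed in the direction $f$.

\subsubsection{The size and the shape of the defect}
\begin{theorem}\label{thm1}
As $c\to0$, the defect \eqref{defect} and the outgoing speeds satisfy
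\begin{align*}
\lim_{t\to+\infty}\norm{w(t)}_{L^2}&=d\,\norm{W}_{L^2}\,c^{11/12}\,(1+O(c^{1/6})),\\
\lim_{t\to+\infty}\norm{\partial_xw(t)}_{L^2}&=d\,\norm{W'}_{L^2}\,c^{17/12}\,(1+O(c^{1/6})),\\
c_1^+-1&=\frac{648}{187}\,\frac{I_1}{I_2}\,d^2\,c^{17/6}\,(1+O(c^{1/6})),\\
1-\frac{c_2^+}{c}&=\frac{6}{I_2}\,d^2\,\norm{W}_{L^2}^2\,c^{5/3}\,(1+O(c^{1/6})).
\end{align*}
\end{theorem}

\begin{remark}
The lower bounds of \cite{MM11} on the defect and on $c_1^+-1$ are therefore sharp. For $1-c_2^+/c$, neither bound in \eqref{MM2} is. The proof also shows that $c_1^+$ has a complete asymptotic expansion in powers of $c^{1/6}$; see \eqref{fullexp}. We have no closed formula for $\norm{W}_{L^2}$ alone.
\end{remark}

We deduce Theorem \ref{thm1} from a formula for the defect itself.

\begin{theorem}\label{thm2}
For all sufficiently small $c>0$ there are $c_1^+=1+O(c^{1/3})$, $c_2^+=c(1+O(c))$, $x_1^+,x_2^+\in\R$ and $w_+\in\cX$ such that the function \eqref{defect} satisfies
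\[
\lim_{t\to+\infty}\norm{w(t)-S(t)w_+}_{H^1}=0 .
\]
Moreover
\begin{equation}\label{profile}
w_+(x)=d\,c^{7/6}\,(W+r_c)(\sqrt c\,x),\qquad\norm{r_c}_{\cX}\lesssim c^{1/6}.
\end{equation}
\end{theorem}

\begin{remark}
Three ingredients below originate in \cite{MM11}: approximate solutions of arbitrary order, the energy method that justifies them during the collision, and the observation that a nonzero multiple of $(Q_c^2)'$ causes the inelasticity. We give complete proofs of the versions we need. Our expansion is one-sided, and we read its coefficient $d$ from two conservation laws, in the spirit of adiabatic soliton perturbation theory \cite{KN}. The main new step is the passage from the end of the collision to $t=+\infty$ with no loss in $c$.
\end{remark}

\begin{proof}[Proof of Theorem \ref{thm1} using Theorem \ref{thm2}]
Since $S(t)w_+\to0$ in $L^\infty$, the parameters in Theorem \ref{thm2} are those of \cite{MM11}. The first two formulas follow from \eqref{profile}.

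Put $\Delta_1=\int Q_{c_1^+}^2-\int Q^2$ and $\Delta_2=\int Q_{c_2^+}^2-\int Q_c^2$. We have $\int Q_\gamma^2=\gamma^{1/6}I_2$ and $\partial_\gamma E(Q_\gamma)=-\frac\gamma2\partial_\gamma\int Q_\gamma^2$. Compare mass and energy at $t=\pm\infty$; all cross terms vanish in the limit. By the mean value theorem,
\[
\Delta_1+\Delta_2=-\norm{w_+}_{L^2}^2,\qquad\tilde c_1\Delta_1+\tilde c_2\Delta_2=\norm{w_+'}_{L^2}^2,
\]
with $\tilde c_1=1+O(c^{1/3})$ and $\tilde c_2=c(1+O(c))$. Hence
\[
(\tilde c_1-\tilde c_2)\Delta_1=\norm{w_+'}_{L^2}^2+\tilde c_2\norm{w_+}_{L^2}^2=\tfrac{108}{187}I_1d^2c^{17/6}(1+O(c^{1/6})),
\]
and then $\Delta_2=-\norm{w_+}_{L^2}^2(1+O(c))$. To conclude, use $\Delta_1=I_2((c_1^+)^{1/6}-1)$ and $\Delta_2=I_2c^{1/6}((c_2^+/c)^{1/6}-1)$.
\end{proof}

\subsection{Organization and notations}
\subsubsection{Organization}
Section \ref{sec2} collects the one-soliton estimates and reduces Theorem \ref{thm2} to two propositions, one for each soliton. They are proved in Sections \ref{sec3} and \ref{sec4}. Appendix \ref{appA} computes $d$, and Appendix \ref{appB} contains the energy estimate.

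\subsubsection{Notations}
Throughout,
\[
h=c^{1/6},\qquad a=\tfrac1{10},\qquad\Lambda Q_\gamma=\partial_\gamma Q_\gamma,\qquad\Lambda Q=\Lambda Q_1 .
\]
Thus $Q_c(x)=h^2Q(h^3x)$, and $h^2\bu(h^9t,h^3x)$ solves \eqref{gkdv} whenever $\bu$ does. The $L^2$ inner product is $(\cdot,\cdot)$. We write $\norm{g}_{H^k_a}=\norm{e^{ax}g}_{H^k}$ and $L^2_a=H^0_a$. Implicit constants never depend on $c$.

\section{Preliminaries and main ideas}\label{sec2}
\subsection{Spectral theory}
The following facts are classical \cite{We}. The kernel of $L$ is spanned by $Q'$, and
\[
L\Lambda Q=-Q,\qquad(\Lambda Q,Q)=I_2/12 .
\]
For each Schwartz function $g\perp Q'$ there is a unique Schwartz function $L^{-1}g\perp Q'$. Also,
\begin{equation}\label{coer}
\norm{g}_{H^1}^2\lesssim(Lg,g)+C(g,Q)^2+C(g,Q')^2
\end{equation}
for a suitable constant $C$, and $Q$ is orbitally stable in $H^1$.

By the implicit function theorem, any function $H^1$-close to a translate of $Q$ can be written uniquely as $(Q_\gamma+g)(\cdot-X)$, with $\gamma-1$ and $g$ small and
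\begin{equation}\label{orth}
(g,Q)=(g,Q')=0 .
\end{equation}
The parameters $(\gamma,X)$ depend smoothly on the function.

Let $A=\partial_xL$. We use the theorem of Pego and Weinstein \cite[Theorem 4.2]{PW}. Its hypothesis, the absence of nonzero embedded eigenvalues, holds for the quartic equation by \cite{Ma06} and \cite[Section 1]{KM}. It states that $A$ generates a strongly continuous semigroup on $L^2_a$, and that $0$ is an isolated eigenvalue with generalized eigenspace $\operatorname{span}\{Q',\Lambda Q\}$. If $P$ is the corresponding spectral projection, then for some $\beta>0$,
\begin{equation}\label{PW}
\norm{e^{tA}(1-P)g}_{L^2_a}\lesssim e^{-3\beta t}\norm{g}_{L^2_a},\qquad t\ge0 .
\end{equation}
Since $(Ag,Q)=0$, it follows that $((1-P)g,Q)=0$ for all $g\in L^2_a$.

\subsection{Linear theory for one soliton}
On an interval $J=[t_0,t_1]$, call a positive Lipschitz function $\omega$ a \emph{weight} if $\omega'\le\beta\omega$. Put
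\[
\norm{g}_\omega=\norm{\omega g}_{L^\infty(J;H^1_a)}+\norm{\omega g}_{L^2(J;H^2_a)} .
\]

\begin{lemma}\label{lemlin}
Let $g\in C(J;H^1_a)\cap L^2(J;H^2_a)$ satisfy \eqref{orth} and
\[
\partial_tg=Ag+p_1(t)\Lambda Q+p_2(t)Q'+F .
\]
Then, uniformly in $J$ and in the weight,
\[
\norm{g}_\omega+\norm{\omega p_1}_{L^2}+\norm{\omega p_2}_{L^2}\lesssim\omega(t_0)\norm{g(t_0)}_{H^1_a}+\norm{\omega F}_{L^2L^2_a}.
\]
\end{lemma}
\begin{proof}
The function $g_\perp=(1-P)g$ solves $\partial_tg_\perp=Ag_\perp+(1-P)F$. We have $\omega(t)\le e^{\beta(t-t')}\omega(t')$ for $t\ge t'$. So \eqref{PW} and Young's inequality bound $\norm{\omega g_\perp}_{L^2L^2_a}$ by the right side.

After conjugation by $e^{ax}$, the symbol of $-\partial_x^3+\partial_x$ has real part $-3a\xi^2-a(1-a^2)$. Treat $4\partial_x(Q^3g_\perp)$ as a source and interpolate $H^1_a$ between $L^2_a$ and $H^2_a$. This gives
\[
\frac{d}{dt}\big(\omega^2\norm{g_\perp}_{H^1_a}^2\big)+a\,\omega^2\norm{g_\perp}_{H^2_a}^2\lesssim\omega^2\big(\norm{g_\perp}_{L^2_a}^2+\norm{F}_{L^2_a}^2\big),
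\]
which bounds $\norm{g_\perp}_\omega$. By \eqref{orth}, $Pg=-(g_\perp,Q')\norm{Q'}_{L^2}^{-2}Q'$, so $\norm{g}_\omega\lesssim\norm{g_\perp}_\omega$. Finally, pairing the equation with $Q$ and $Q'$ gives $|p_1|+|p_2|\lesssim\norm{g}_{L^2_a}+\norm{F}_{L^2_a}$.
\end{proof}

We now construct $W$. Since $(f,Q)=0$, we have $Pf=b_0Q'$ for some $b_0$. Define
\[
g^0(t)=e^{tA}(f-b_0Q')+b(t)Q',
\]
where $b(t)$ is chosen so that $(g^0,Q')=0$. Then $g^0$ satisfies \eqref{orth} and
\begin{equation}\label{g0}
\partial_tg^0=Ag^0+\dot b\,Q',\qquad g^0(0)=f-(f,Q')\norm{Q'}_{L^2}^{-2}Q' .
\end{equation}
Apply \eqref{PW} to $A^k(f-b_0Q')$ for each $k$. We find that $b$, $\dot b$ and all the norms $\norm{g^0}_{H^k_a}$ are $O(e^{-3\beta t})$. Set
\begin{equation}\label{Wformula}
H^0=-4\partial_x(Q^3g^0)+\dot b\,Q',\qquad W=g^0(0)+\int_0^\infty S(-t)H^0(t,\cdot-t)\,dt .
\end{equation}

\begin{lemma}\label{lemW}
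The function $W$ belongs to $H^\infty\cap\cX$ and satisfies \eqref{defW}.
\end{lemma}
\begin{proof}
The function $g^0(t,x-t)$ solves the Airy equation with source $H^0(t,x-t)$. This source decays exponentially in time, in $L^1$ and in every $H^k$. This proves the regularity of $W$ and the limit in \eqref{defW}.

The quantity $(Lg^0,g^0)$ is conserved, and $\int Q^3(g^0)^2\to0$. Hence $\norm{W}_{L^2}^2+\norm{W'}_{L^2}^2=(Lf,f)$. From $LQ'=0$ we get $L(QQ')=-3Q'Q''$, so
\[
(Lf,f)=-12\int Q(Q')^2Q''=4\int(Q')^4 .
\]
Now use $(Q')^2=Q^2-\frac25Q^5$ and $\int Q^{r+3}=\frac{5r}{2r+3}\int Q^r$. They give $\int(Q')^4=(1-\frac{16}{11}+\frac{112}{187})I_1=\frac{27}{187}I_1$.
\end{proof}

\subsection{Some technical preparations}
The next proposition describes one soliton exposed to an incoming wave $v$ and to a source $G$. We apply it twice, at two different scales. Splitting off an exact small solution, so that the rest lies in a weighted space, is a device of Mizumachi \cite{Mi09}.

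\begin{proposition}\label{channel}
There is $\theta_0>0$ with the following property. Let $u,v\in C(J;H^\infty)$ satisfy $\cN(v)=0$ and $\cN(u)=G\in C(J;H^1_a)$. Suppose that
\[
u=v+Q_{\gamma(t)}(x-X(t))+\eta,\qquad\gamma,X\in C^1(J).
\]
Write $g,\tilde v,\tilde G$ for $\eta,v,G$ in the variable $y=x-X(t)$. Assume \eqref{orth}, $g(t_0)\in H^1_a$, and
\[
\theta:=\sup_J\big(\norm{\eta}_{H^1}+\norm{v}_{H^1}+|\gamma-1|+\norm{\tilde G}_{L^2_a}\big)\le\theta_0 .
\]
Put $e(t)=\norm{\sech(y/2)\tilde v}_{H^1}+\norm{\tilde G}_{L^2_a}$. Then
\begin{gather}
|\dot\gamma|+|\dot X-\gamma|\lesssim\min\big(\theta,\norm{g}_{H^1_a}+e\big),\label{ch1}\\
\partial_tg=Ag-\dot\gamma\Lambda Q+(\dot X-\gamma)Q'+F,\qquad\norm{F}_{L^2_a}\lesssim\theta\norm{g}_{H^1_a}+e,\label{ch2}
\end{gather}
and for every weight $\omega$,
\begin{equation}\label{ch3}
\norm{g}_\omega\lesssim\omega(t_0)\norm{g(t_0)}_{H^1_a}+\norm{\omega e}_{L^2}.
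\end{equation}
\end{proposition}
\begin{proof}
The equation in \eqref{ch2} holds with
\begin{align*}
F={}&(\dot X-1)\partial_yg-\partial_y(Z_1+Z_2g)+\tilde G\\
&-\dot\gamma(\Lambda Q_\gamma-\Lambda Q)+(\dot X-\gamma)(Q_\gamma'-Q').
\end{align*}
Here $Z_1=(Q_\gamma+\tilde v)^4-Q_\gamma^4-\tilde v^4$, and $Z_2$ is the polynomial defined by
\[
Z_2g=(Q_\gamma+\tilde v+g)^4-(Q_\gamma+\tilde v)^4-4Q^3g .
\]
Every term of $Z_1$ contains both $Q_\gamma$ and $\tilde v$, so $\norm{Z_1}_{H^1_a}\lesssim e$. Also $\norm{Z_2}_{H^1}\lesssim\theta$, and hence $\norm{Z_2g}_{H^1_a}\lesssim\theta\norm{g}_{H^1_a}$.

The function $g$ solves a linear equation whose coefficients are smooth and bounded on $J$, with a source in $C(J;H^1_a)$. Kato's energy estimate \cite{Kato} with the bounded weights $e^{ay}/(1+e^{ay}/n)$, $n\to\infty$, shows that $g\in L^\infty H^1_a$. The dissipative estimate in the proof of Lemma \ref{lemlin} then gives $g\in C(J;H^1_a)\cap L^2(J;H^2_a)$.

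Pair the equation with $Q$ and $Q'$ and use \eqref{orth}. The resulting system for $(\dot\gamma,\dot X-\gamma)$ is an $O(\theta)$ perturbation of an invertible diagonal system. Its right side is $O(\theta)$, and it is also $O(\norm{g}_{H^1_a}+e)$. This proves \eqref{ch1}, and the bound on $F$ follows. Lemma \ref{lemlin} gives \eqref{ch3} once the term $\theta\norm{g}_{H^1_a}$ is absorbed.
\end{proof}

Far from the solitons we use Tao's small data theory. In \cite[Section 4]{Tao} he constructs a solution space, embedded in $L^\infty\cX$, and a source space, containing $L^1\cX$. The Duhamel operator maps the second to the first, and $(\eta_1,\dots,\eta_4)\mapsto\partial_x(\eta_1\eta_2\eta_3\eta_4)$ is bounded from the first to the second. The contraction principle then gives the following.

\begin{lemma}[\cite{Tao}]\label{tao}
Let $\eta\in C([0,t_1);H^\infty)$ solve $\cN(\eta)=G$, and suppose that $\delta=\norm{\eta(0)}_\cX+\norm{G}_{L^1\cX}$ is sufficiently small. Then
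\[
\sup_t\Big\|S(-t)\eta(t)-\eta(0)-\int_0^tS(-t')G(t')\,dt'\Big\|_\cX\lesssim\delta^4 .
\]
If $t_1=\infty$, then $S(-t)\eta(t)$ converges in $\cX$ as $t\to\infty$.
\end{lemma}

\subsection{Main ideas for the proof of Theorem \ref{thm2}}
The large soliton takes a time of order $h^{-3}$ to cross the small one, which evolves only on the time scale $h^{-9}$. Seen from the small soliton, the crossing is an instantaneous kick. The first proposition computes the kick and shows that the large soliton has almost no effect afterwards. The second computes the response to the kick.

\subsubsection{The wave transmitted by the large soliton}
\begin{proposition}\label{propA}
For small $h$ there are $T>0$ and $z_0\in\R$ with $h^9T+|z_0|\lesssim h^3$, and $C^1$ functions $c_1,x_1$ on $[T,\infty)$, with the following properties. The limit $c_1^+=\lim c_1(t)=1+O(h^2)$ exists, and so does $\lim(x_1(t)-c_1^+t)$. Define $\bu$ by
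\begin{equation}\label{defbu}
U(t,x)=Q_{c_1(t)}(x-x_1(t))+h^2\bu\big(h^9(t-T),h^3x-z_0\big).
\end{equation}
Then $\bu\in C([0,\infty);H^\infty)$ and $\bG:=\cN(\bu)\in C([0,\infty);H^1_a)$. With $\kappa=dh^5$ and some $\epsilon\simeq h^6$,
\begin{equation}\label{kick}
\norm{\bu(0)-Q-\kappa f}_{\cX\cap H^1_a}+\norm{e^{\beta\tau}\bG}_{L^2_\tau L^2_a\cap L^\infty_\tau L^2_a}+\norm{\bG}_{L^1_\tau\cX}\le\epsilon .
\end{equation}
\end{proposition}

\subsubsection{The wave radiated by the small soliton}
\begin{proposition}\label{propB}
Let $\kappa>0$ be small and $\kappa^2\le\epsilon\le\kappa$. Let $\bu\in C([0,\infty);H^\infty)$ and $\bG=\cN(\bu)\in C([0,\infty);H^1_a)$ satisfy \eqref{kick}. Then there are $\gamma^+$, $Z^+$ and $\bw\in\cX$ such that
\begin{gather*}
\lim_{\tau\to\infty}\norm{\bu(\tau)-Q_{\gamma^+}(\cdot-\gamma^+\tau-Z^+)-S(\tau)\bw}_{H^1}=0,\\
|\gamma^+-1|+\norm{\bw-\kappa W}_\cX\lesssim\epsilon .
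\end{gather*}
\end{proposition}

\subsubsection{Proof of Theorem \ref{thm2} using Propositions \ref{propA} and \ref{propB}}
Apply Proposition \ref{propB} to the function $\bu$ in \eqref{defbu} and undo the scaling. We obtain the convergence in Theorem \ref{thm2}, with $c_2^+=c\gamma^+$ and
\[
w_+(x)=h^2\big(S(-h^9T)\bw\big)(h^3x-z_0).
\]
Since $W\in H^\infty\cap\cX$,
\[
\norm{(S(-h^9T)\bw)(\cdot-z_0)-\kappa W}_\cX\lesssim h^6+\kappa(h^9T+|z_0|)\lesssim h^6 .
\]
As $h^2\kappa=dc^{7/6}$, this is \eqref{profile}. \qed

\section{Proof of Proposition \ref{propA}}\label{sec3}
\subsection{Formal expansion}
Let $\cD$ be the space of smooth functions on $\R$ each of whose derivatives is $O(\langle s\rangle^ne^{-|s|})$ for some $n$. Let
\[
\cC=\{p:\ p'\in\cD,\ p(-\infty)=0\}.
\]
Then $\cC$ is an algebra containing $\cD$. The space $\cD$ is stable under differentiation, and under multiplication by smooth functions whose derivatives all have polynomial growth. We write $\cC\otimes\mathcal S$ for the finite sums of products $p(s)g(y)$ with $p\in\cC$ and $g$ a Schwartz function. Fix a smooth function $\chi$ equal to $1$ on $(-\infty,-1]$ and to $0$ on $[1,\infty)$.

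We look for three formal power series in $h$,
\[
\varphi=Q(y)+\sum_{k\ge2}h^k\varphi_k(s,y),\qquad\sigma=\sum_{k\ge2}h^k\sigma_k(s),\qquad\psi=\sum_{k\ge5}h^k\psi_k,
\]
where $\varphi_k\in\cC\otimes\mathcal S$, $(\varphi_k(s),Q')=0$, $\sigma_k\in\cC$ and $\psi_k\in\cD$. We call $(\varphi_k,\sigma_k,\psi_k)$ the unknowns of \emph{level} $k$. The variables are
\[
s=h^3t,\qquad y=x-X(t),\qquad X(t)=t+h^{-3}\zeta(s),\qquad\zeta(s)=\int_{-\infty}^s\sigma .
\]
Thus $\dot X=1+\sigma$, $h^9t=h^6s$ and $h^3x=s+\zeta+h^3y$.

The wave ahead of the large soliton is $\bv^+(\tau,z)=Q(z-\tau)$. The wave behind it is the formal Taylor series $\bv^-=\sum_n\tau^n\bv_n(z)$ that solves \eqref{gkdv} with $\bv_0=Q+h^{-2}\psi$. Each $\bv_n$ is a polynomial, without constant term, in $\bv_0$ and its derivatives. Expand
\[
B^\pm(s,y)=h^2\bv^\pm(h^6s,\,s+\zeta(s)+h^3y)
\]
in powers of $h$, and put $B=B^+$ and $\Omega=B^--B^+$. The coefficients of these series are polynomials in $y$ with coefficients in $\cD$. Moreover
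\begin{equation}\label{sizes}
\begin{gathered}
B=h^2Q(s+\zeta)+O(h^5),\qquad\partial_yB=h^5Q'(s+\zeta)+O(h^8),\\
\Omega=\psi(s+\zeta)+O(h^8).
\end{gathered}
\end{equation}
A subscript $k$ will denote the coefficient of $h^k$. The coefficients $B_k$ and $\Omega_k-\psi_k(s)$ depend only on levels below $k$.

Our ansatz is $B+u$ with $u=\varphi+\chi\Omega$. Define
\[
\Psi(u)=u_{yy}-(1+\sigma)u+(B+u)^4-B^4 .
\]
Both $B^\pm$ solve \eqref{gkdv}, so $h^3\partial_s\Omega+\partial_y\Psi(\Omega)=0$. The error of the ansatz is therefore
\begin{equation}\label{error}
\begin{aligned}
\cE&:=h^3\partial_su+\partial_y\Psi(u)\\
&=h^3\partial_s\varphi+\partial_y\big(\Psi(u)-\chi\Psi(\Omega)\big)+\chi'\Psi(\Omega).
\end{aligned}
\end{equation}
Its coefficients lie in $\cC\otimes\mathcal S$. Integration gives a first balance law,
\begin{equation}\label{bal1}
\int\cE\,dy=h^3\partial_s\int\varphi\,dy+\int\chi'\Psi(\Omega)\,dy .
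\end{equation}
For the second, note that $u\,\partial_y\Psi(u)=\partial_yK(u)+B_y\Gamma(u)$, where
\begin{align*}
\Gamma(u)&=(B+u)^4-B^4-4B^3u,\\
K(u)&=uu_{yy}-\tfrac12u_y^2-\tfrac12(1+\sigma)u^2+u(B+u)^4-\tfrac15\big((B+u)^5-B^5\big).
\end{align*}
Both are at least quadratic in $u$. Subtract $\chi$ times the same identity for $\Omega$, and integrate:
\begin{equation}\label{bal2}
\int u\cE\,dy=\cM:=\int\Big[\tfrac12h^3\partial_s(u^2-\chi\Omega^2)+B_y\big(\Gamma(u)-\chi\Gamma(\Omega)\big)+\chi'K(\Omega)\Big]dy .
\end{equation}

\begin{lemma}\label{formal}
The three series can be chosen so that $\cE=0$.
\end{lemma}
\begin{proof}
By \eqref{sizes}, $B_y$ and $\Omega$ are $O(h^5)$. Hence $\cM=O(h^5)$, and
\begin{equation}\label{Mk}
\cM_{k+3}=\partial_s(\varphi_k+\psi_k\chi,Q)+p_k,
\end{equation}
where $p_k$ depends only on levels below $k$. We have $p_k\in\cD$, because each term of $\cM$ contains a derivative in $s$, a factor $B_y$, or a factor $\Omega$.

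We show by induction that the levels up to $k$ can be chosen so that $\cE=O(h^{k+1})$ and $\cM=O(h^{k+4})$. This holds for $k=1$. Let $k\ge2$ and assume it for $k-1$. By \eqref{error},
\[
\cE_k=-A\varphi_k-\sigma_kQ'-\psi_kA\chi+F_k,
\]
where $F_k\in\cC\otimes\mathcal S$ depends only on lower levels. Take the unknowns of level $k$ equal to zero for a moment. Then \eqref{bal1} shows that $\int F_k\,dy$ lies in $\cD$ and vanishes if $k\le4$. Also, \eqref{bal2} shows that $(F_k,Q)=\cM_k=0$.

Now choose $\psi_k=-\int F_k\,dy$, and put $\tilde F_k=F_k-\psi_kA\chi$. The function $A\chi$ is a Schwartz function with $\int A\chi=-1$ and $(A\chi,Q)=0$. Hence $\int\tilde F_k\,dy=(\tilde F_k,Q)=0$. So the primitive $\partial_y^{-1}\tilde F_k$ is a Schwartz function of $y$, orthogonal to $Q'$. Since $A\Lambda Q=-Q'$, the choice
\[
\varphi_k=L^{-1}\partial_y^{-1}\tilde F_k+\sigma_k\Lambda Q
\]
gives $\cE_k=0$ for every $\sigma_k\in\cC$. By \eqref{Mk}, $\cM_{k+3}$ is then $(\Lambda Q,Q)\sigma_k'$ plus a known element of $\cD$. Exactly one $\sigma_k\in\cC$ makes it vanish.
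\end{proof}

\subsection{The transmitted wave}
For $(b,\lambda)$ near $(0,1)$, let $\Phi_{b,\lambda}$ be the even decaying solution near $Q$ of
\begin{equation}\label{Phi}
\Phi''-\lambda\Phi+(b+\Phi)^4-b^4=0 .
\end{equation}
Thus $b+\Phi_{b,\lambda}$ is a solitary wave of speed $\lambda$ on the constant background $b$. It depends smoothly on $(b,\lambda)$. Put $m(b,\lambda)=\int\Phi_{b,\lambda}$ and $n(b,\lambda)=\int\Phi_{b,\lambda}^2$. Since $\partial_\lambda n(0,1)=I_2/6\ne0$, there is a unique smooth function $\lambda(b)$ near $b=0$ with
\begin{equation}\label{adiab}
\frac{d}{db}\,n(b,\lambda(b))=-2m(b,\lambda(b)),\qquad\lambda(0)=1 .
\end{equation}
We compute in Appendix \ref{appA} that
\begin{equation}\label{mstar}
m_*(b):=m(b,\lambda(b))=I_1+m_1b-d\,b^2+O(b^3),\qquad m_1=\frac{I_1^2}{3I_2}-\frac{10}{3}.
\end{equation}

\begin{lemma}\label{trans}
The series of Lemma \ref{formal} satisfy $\psi=-h^5m_1Q'+h^7d\,f+O(h^8)$.
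\end{lemma}
\begin{proof}
Let $b=h^2Q(s+\zeta(s))$. By \eqref{sizes},
\[
B=b+O(h^5),\qquad(1+\sigma)B_y=h^3\partial_sb+O(h^8).
\]
The series $\Omega$ and $h^3\partial_s\varphi$ are $O(h^5)$. So $\cE=0$ says that $\varphi$ solves \eqref{Phi} with $\lambda=1+\sigma$, modulo $h^5$. Since $L$ is injective on the orthogonal complement of $Q'$, it follows that $\varphi=\Phi_{b,1+\sigma}+O(h^5)$.

Integrating \eqref{Phi} gives
\[
\int\big(\Gamma(u)-\chi\Gamma(\Omega)\big)\,dy=(1+\sigma)\,m(b,1+\sigma)+O(h^5).
\]
Hence $\cM=0$, divided by $\frac12h^3$, reads
\[
\partial_s\big[n(b,1+\sigma)\big]+2m(b,1+\sigma)\,\partial_sb=O(h^5).
\]
Together with $\sigma(-\infty)=0$, this relation determines $\sigma_2,\sigma_3,\sigma_4$ in turn. By \eqref{adiab}, it is satisfied by $1+\sigma=\lambda(b)$. Therefore $\int\varphi\,dy=m_*(b)+O(h^5)$.

Finally, $\Psi(\Omega)=-(1+\sigma)\psi(s+\zeta)+O(h^8)$ and $\int\chi'=-1$. So \eqref{bal1} becomes
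\begin{align*}
(1+\sigma)\psi(s+\zeta)&=-h^3m_*'(b)\,\partial_sb+O(h^8)\\
&=-h^5(1+\sigma)\,m_*'(b)\,Q'(s+\zeta)+O(h^8).
\end{align*}
Thus $\psi=-h^5m_*'(h^2Q)Q'+O(h^8)$, and we conclude by \eqref{mstar}.
\end{proof}

\subsection{The approximate solution}
Let $M$ be a large integer, to be fixed at the end of this section, and put
\[
T=Mh^{-3}|\ln h| .
\]
Until $M$ is fixed, implicit constants and the smallness of $h$ may depend on it. \emph{The letter $C$ in an exponent of $h$ denotes a number independent of $M$.}

Truncate $\varphi,\sigma,\psi$ after level $M$, and $\bv^-$ after the power $\tau^M$. These are now functions, for which we keep the same names. Set $v^\pm(t,x)=h^2\bv^\pm(h^9t,h^3x)$ and
\[
V=\varphi(h^3t,y)+(1-\chi(y))v^++\chi(y)v^-,\qquad c_*=1+\sigma(+\infty).
\]

\begin{lemma}\label{approx}
For $|t|\le T$ we have $\norm{V}_{H^2}\lesssim1$ and
\begin{gather}
\norm{V-Q(\cdot-X)}_{H^1}+|\dot X-1|\lesssim h^{1/2},\qquad\norm{\partial_tV+\dot X\partial_xV}_{H^1}+|\ddot X|\lesssim h^{7/2},\label{V1}\\
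\norm{\cN(V)}_{H^1}\lesssim h^M .\label{V2}
\end{gather}
At the endpoints, $X(T)=T(1+O(h^2))$ and
\begin{equation}\label{V3}
\norm{V(-T)-V_0(-T)}_{H^1}+\norm{V(T)-Q_{c_*}(\cdot-X(T))-v^-(T)}_{H^1}\lesssim h^{M/2-C}.
\end{equation}
\end{lemma}
\begin{proof}
For $|t|\le T$ we have $|s|\le M|\ln h|$ and $|h^9t|\le h^5$, so the profiles $\bv^\pm$ obey the bounds defining $\cD$ uniformly. Hence $\norm{v^\pm}_{H^2}\lesssim h^{1/2}$ and $\norm{\partial_{t,x}v^\pm}_{H^1}\lesssim h^{7/2}$. The operator $\partial_t+\dot X\partial_x$ annihilates $\chi(y)$ and maps $\varphi$ to $h^3\partial_s\varphi=O(h^5)$. Also $\sigma=O(h^2)$. This gives \eqref{V1} and the estimate of $X(T)$.

By construction $\norm{\cN(v^-)}_{H^1}\lesssim(h^9T)^M$. Each term of $\cN(V)-\chi\cN(v^-)$ contains a derivative of $\varphi$, $\varphi$ itself, or a factor supported in $|y|\le1$. This difference is thus a smooth function of $(h,s,y)$, of Schwartz class in $y$, whose derivatives grow at most polynomially in $s$. By Lemma \ref{formal}, its Taylor expansion at $h=0$ vanishes through order $M$. Taylor's formula gives \eqref{V2}.

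At $s=\pm M|\ln h|$, elements of $\cC$ are within $O(h^{M/2})$ of their limits, and $\zeta(-M|\ln h|)=O(h^{M/2})$. At $t=\pm T$, the $H^1$ norms of $v^+$ and $v^-$ on $|x|\ge\frac34T$ are $O(h^{M/2})$. This proves the first half of \eqref{V3}.

For the second half, let $s\to+\infty$ in the formal identity $\cE=0$. The limit of $\varphi$ formally solves \eqref{Phi} with $b=0$ and $\lambda=1+\sigma(+\infty)$, and it is orthogonal to $Q'$. Its truncation is therefore $Q_{c_*}+O(h^{M+1})$.
\end{proof}

\subsection{The solution up to the end of the collision}
The following estimate is a version of the one used in \cite[Section 4]{MM11}. It is proved in Appendix \ref{appB}.

\begin{lemma}\label{energy}
There are $\theta_1,C_1>0$ with the following property. Let $V\in C^1([t_0,t_1];H^\infty)$ and $X\in C^2([t_0,t_1])$ satisfy $\norm{V}_{H^2}\lesssim1$ and
\begin{gather*}
\norm{V-Q(\cdot-X)}_{H^1}+|\dot X-1|\le\theta_1,\qquad\norm{\partial_tV+\dot X\partial_xV}_{H^1}+|\ddot X|\le\nu\le1,\\
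\norm{\cN(V)}_{H^1}\le e(t)\le\theta_1 .
\end{gather*}
Let $u\in C([t_0,t_1];H^\infty)$ solve \eqref{gkdv}, and put
\[
\delta(t)=e^{C_1\nu(t-t_0)}\norm{u(t_0)-V(t_0)}_{H^1}+\int_{t_0}^te^{C_1\nu(t-t')}e(t')\,dt' .
\]
If $\delta(t_1)\le\theta_1$, then $\norm{u(t)-V(t)}_{H^1}\lesssim\delta(t)+\int_{t_0}^t\delta$ on $[t_0,t_1]$.
\end{lemma}

Let $u_n$ be the solution of \eqref{gkdv} with $u_n(-n)=V_0(-n)$. By \cite[Theorem 1 and its proof]{Ma05}, for fixed $c$ we have $U\in C(\R;H^\infty)$, and along a subsequence $u_n(t)\rightharpoonup U(t)$ in $H^1$ for each $t$. All bounds below are uniform in $n$.

Apply Lemma \ref{energy} on $[-n,-T]$ to $V_0$, with $X=t$, $\nu\simeq h^{7/2}$ and $e(t)\simeq e^{-h^3|t|/2}$. Since $C_1\nu\le h^3/4$, we get
\begin{equation}\label{before}
\norm{u_n(t)-V_0(t)}_{H^1}\lesssim h^{-6}e^{-h^3|t|/2},\qquad-n\le t\le-T .
\end{equation}
Next apply it on $[-T,T]$ to $V$. We use Lemma \ref{approx} and the fact that $\nu T\to0$ as $h\to0$. After letting $n\to\infty$, we obtain
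\begin{equation}\label{atT}
\norm{U(T)-Q_{c_*}(\cdot-X(T))-v^-(T)}_{H^1}\lesssim h^{M/2-C}.
\end{equation}

We also need a crude bound at low frequencies. We have
\[
(\partial_t+\partial_x^3)(u_n-V_0)=-\partial_x\big(u_n^4-Q(x-t)^4-Q_c(x-ct)^4\big).
\]
The $L^2$ norm of the bracket is bounded on $[-T,T]$, and it is controlled by \eqref{before} for $t\le-T$. So $\norm{U(T)-V_0(T)}_{\dot H^{-1}}\lesssim h^{-C}$. Since $L^1\cap L^2\subset\dot H^{-1/3}$, it follows that
\begin{equation}\label{low}
\norm{U(T)}_{\dot H^{-1/3}}\lesssim h^{-C}.
\end{equation}

\subsection{The large soliton for all times}
We now use that the large soliton meets no incoming wave other than $v^+=Q_c(x-ct)$. Since $\norm{Q_c}_{H^1}\lesssim h^{1/2}$, orbital stability keeps $u_n$ as close as we wish to the translates of $Q$, for all $t\ge-n$, once $h$ is small. We can therefore write
\begin{equation}\label{dec1}
u_n=v^++Q_{c_1(t)}(x-x_1(t))+\eta,\qquad g(t,y)=\eta(t,y+x_1(t)),
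\end{equation}
with \eqref{orth} and $g(-n)=0$. Proposition \ref{channel} applies with $v=v^+$, $G=0$ and $\theta$ as small as we wish. In particular $|\dot x_1-1|\le\frac1{20}$. Take
\[
\omega(t)=\exp\big(\tfrac12h^3|x_1(t)-ct|\big).
\]
This is a weight, because $|\omega'|\le h^3\omega$. From $Q_c(x)\lesssim h^2e^{-h^3|x|}$ we get $e\lesssim h^2\omega^{-2}$, and so $\norm{\omega e}_{L^2\cap L^\infty}\lesssim h^{1/2}$. By \eqref{ch1} and \eqref{ch3},
\begin{equation}\label{large}
\norm{g}_\omega+\norm{\omega(|\dot c_1|+|\dot x_1-c_1|)}_{L^2\cap L^\infty}\lesssim h^{1/2}.
\end{equation}

The parameters are uniformly Lipschitz, and they are locally bounded by \eqref{before}. Along a subsequence they converge locally uniformly. The conditions \eqref{orth}, the smallness of $\theta$ and the bound on $\norm{g}_\omega$ survive in the weak limit, and \eqref{ch1} applies again. So $U$ has a decomposition \eqref{dec1} satisfying \eqref{large} on $\R$. From now on the notation refers to $U$.

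At time $T$, the pairings of $v^\pm(T)$ with $Q(\cdot-X(T))$ and $Q'(\cdot-X(T))$ are $O(h^{M/2})$. Hence \eqref{atT} and the uniqueness of the decomposition give
\begin{equation}\label{match}
|c_1(T)-c_*|+|x_1(T)-X(T)|\lesssim h^{M/2-C}.
\end{equation}
Consequently, for $t\ge T$,
\begin{equation}\label{omega}
0.9\,t\le x_1(t)\le1.1\,t,\qquad\omega(t)\ge e^{0.4\,h^3t}.
\end{equation}
By \eqref{large}, $\dot c_1$ and $\dot x_1-c_1$ decay exponentially. So $c_1(t)$ and $x_1(t)-c_1^+t$ converge, and
\begin{equation}\label{fullexp}
c_1^+=1+\sum_{k=2}^Mh^k\sigma_k(+\infty)+O(h^{M/3-C}).
\end{equation}
The coefficients $\sigma_k$ do not depend on $M$. Thus \eqref{fullexp} is a complete expansion, and in particular $c_1^+=1+O(h^2)$.

\subsection{Conclusion}
Let $R=Q_{c_1}(\cdot-x_1)$ and $q=U-R=v^++\eta$. Define $\bu$ by \eqref{defbu}, with $z_0=h^3m_1+h^9T$. In passing from $q$ to $\bu$, each norm in \eqref{kick} changes by at most a factor $h^{-C}$, and the weight $e^{az}$ corresponds to $e^{ah^3x}$.

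\subsubsection{The source}
We have
\[
\cN(q)=-\partial_x\big((R+q)^4-R^4-q^4\big)-\dot c_1\Lambda Q_{c_1}(\cdot-x_1)+(\dot x_1-c_1)\partial_xR .
\]
Each term is smooth and localized at $x_1$. Each contains a factor $q$, $\dot c_1$ or $\dot x_1-c_1$. Since $q$ is bounded in $H^1$, \eqref{large} gives
\[
\big\|\omega\cosh(\tfrac{x-x_1}2)\,\cN(q)\big\|_{L^2_tH^1\cap L^\infty_tL^2}\lesssim1 .
\]
By \eqref{omega}, for $t\ge T$,
\[
e^{\beta h^9t}\,(1+e^{ah^3x})\lesssim e^{-h^3t/5}\,\omega(t)\cosh(\tfrac{x-x_1}2).
\]
Use also $L^1\cap H^1\subset\cX$ and the Cauchy--Schwarz inequality in time. The two norms of $\bG$ in \eqref{kick} are then $O(h^{M/5-C})$.

\subsubsection{The datum}
Put $D=q(T)-v^-(T)$. By \eqref{atT}, \eqref{match} and \eqref{low},
\[
\norm{D}_{H^1}\lesssim h^{M/2-C},\qquad\norm{D}_{\dot H^{-1/3}}\lesssim h^{-C}.
\]
Next, $D=\eta+v^+-v^-$ at time $T$, and $e^{2ah^3x}\le h^{-M/4}(1+e^{a(x-x_1(T))})$ by \eqref{omega}. So \eqref{large} and the decay of $\bv^\pm$ give $\norm{e^{2ah^3x}D}_{H^1}\lesssim h^{-M/4-C}$. By the Cauchy--Schwarz inequality,
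\[
\norm{D}_\cX+\norm{e^{ah^3x}D}_{H^1}\lesssim h^{M/8-C}.
\]
We now fix $M$ so large that this error and the source are $O(h^6)$ after rescaling.

It remains to evaluate $\bv^-$ at $\tau=h^9T$. By Lemma \ref{trans},
\[
\bv^-(0)=Q(\cdot-h^3m_1)+dh^5f+O(h^6)
\]
in $\cX$ and in every $H^k\cap H^k_a$. The Taylor coefficients of $\bv^-$ in $\tau$ therefore differ by $O(h^5)$ from those of the exact solution $Q(z-h^3m_1-\tau)$. It follows that
\[
\bv^-(h^9T,\cdot+z_0)=Q+dh^5f+O\big(h^6+h^5(h^9T+|z_0|)\big)
\]
in $\cX\cap H^1_a$. The error is $O(h^6)$, which proves \eqref{kick}. \qed

\section{Proof of Proposition \ref{propB}}\label{sec4}
Write
\[
\bu=Q_{\gamma(\tau)}(z-Z(\tau))+\eta,\qquad g(\tau,y)=\eta(\tau,y+Z(\tau)),
\]
with \eqref{orth}. We expand the orthogonality conditions at $\tau=0$, using $(f,Q)=0$, $\kappa^2\le\epsilon$ and \eqref{g0}. This gives $\gamma(0)=1+O(\epsilon)$, $Z(0)=O(\kappa)$, and
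\begin{equation}\label{init}
\norm{g(0)-\kappa g^0(0)}_{H^1_a}+\norm{\eta(0)-\kappa g^0(0)}_\cX\lesssim\epsilon .
\end{equation}
The remainder solves
\begin{equation}\label{eta}
\cN(\eta)=H(\tau,z-Z)+\bG,
\end{equation}
where
\[
H=-\partial_y\big((Q_\gamma+g)^4-Q_\gamma^4-g^4\big)-\dot\gamma\Lambda Q_\gamma+(\dot Z-\gamma)Q_\gamma' .
\]
In this section $\omega=e^{\beta\tau}$. Note that, for any $\tilde H$,
\begin{equation}\label{L1}
\norm{\tilde H(\tau,\cdot-Z)}_{L^1\cX}\lesssim\norm{\omega\cosh(y/2)\tilde H}_{L^2H^1}.
\end{equation}

\subsection{A priori estimates}
Consider an interval $[0,\tau_1]$ on which $\norm{\eta}_{H^1}+|\gamma-1|\le\theta_0/2$ and $Z\ge-1$. Proposition \ref{channel} applies there with $v=0$ and $G=\bG$. It gives $\dot Z>0$, after decreasing $\theta_0$ if necessary, and
\begin{equation}\label{apriori}
\norm{g}_\omega+\norm{\omega(|\dot\gamma|+|\dot Z-\gamma|)}_{L^2}\lesssim\kappa .
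\end{equation}
Each term of $H$ is localized, so
\[
\norm{\cosh(y/2)H}_{H^1}\lesssim\norm{g}_{H^2_a}+|\dot\gamma|+|\dot Z-\gamma| .
\]
By \eqref{L1}, the right side of \eqref{eta} is $O(\kappa)$ in $L^1\cX$. Lemma \ref{tao} and \eqref{apriori} then yield
\begin{equation}\label{small}
\norm{\eta}_{L^\infty\cX}+\norm{\gamma-1}_{L^\infty}\lesssim\kappa .
\end{equation}
This improves the assumptions made on $[0,\tau_1]$. By continuity, \eqref{apriori} and \eqref{small} hold on $[0,\infty)$. In particular $\gamma(\tau)$ converges exponentially fast to some $\gamma^+$, and $Z(\tau)-\gamma^+\tau$ converges. By Lemma \ref{tao}, $S(-\tau)\eta(\tau)$ converges in $\cX$ to some $\bw$. This proves the convergence statement.

\subsection{Comparison with the linear flow}
By \eqref{small}, we now have $\theta\lesssim\kappa$ in Proposition \ref{channel}. The function $F$ in \eqref{ch2} therefore satisfies $\norm{\omega F}_{L^2L^2_a}\lesssim\kappa^2+\epsilon\lesssim\epsilon$. By \eqref{g0}, the difference $g-\kappa g^0$ satisfies \eqref{orth} and
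\[
\partial_\tau(g-\kappa g^0)=A(g-\kappa g^0)-\dot\gamma\Lambda Q+(\dot Z-\gamma-\kappa\dot b)Q'+F .
\]
Lemma \ref{lemlin} and \eqref{init} give
\begin{equation}\label{compare}
\norm{g-\kappa g^0}_\omega+\norm{\omega\dot\gamma}_{L^2}+\norm{\omega(\dot Z-\gamma-\kappa\dot b)}_{L^2}\lesssim\epsilon .
\end{equation}
Hence $|\gamma-1|\lesssim\epsilon$ on $[0,\infty)$, and $|Z(\tau)-\tau|\lesssim\kappa+\epsilon\tau$.

\subsection{Conclusion}
Compare $H$ with the function $H^0$ in \eqref{Wformula}. The linear terms of $H-\kappa H^0$ are controlled by \eqref{compare}. Each remaining term carries an extra factor $g$ or $\gamma-1$, which is $O(\kappa)$ by \eqref{small}. Therefore
\[
\norm{\omega\cosh(y/2)(H-\kappa H^0)}_{L^2H^1}\lesssim\epsilon+\kappa^2\lesssim\epsilon .
\]
Since $H^0$ is smooth and decays exponentially in $\tau$,
\[
\kappa\norm{H^0(\tau,\cdot-Z)-H^0(\tau,\cdot-\tau)}_{L^1\cX}\lesssim\kappa\int_0^\infty(\kappa+\epsilon\tau)e^{-3\beta\tau}\,d\t\tau\lesssim\epsilon .
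\]
We insert these bounds, together with \eqref{kick}, \eqref{init} and \eqref{L1}, into Lemma \ref{tao}. In $\cX$,
\[
\bw=\kappa\Big(g^0(0)+\int_0^\infty S(-\tau)H^0(\tau,\cdot-\tau)\,d\tau\Big)+O(\epsilon+\kappa^4)=\kappa W+O(\epsilon).
\]
This completes the proof. \qed

\appendix
\section{Proof of the expansion \eqref{mstar}}\label{appA}
The first integral of \eqref{Phi} is $(\Phi')^2=\Phi^2p(\Phi)$, where
\[
p(\phi)=\lambda-4b^3-4b^2\phi-2b\phi^2-\tfrac25\phi^3 .
\]
Hence $m=2\int p^{-1/2}\,d\phi$ and $n=2\int\phi\,p^{-1/2}\,d\phi$, with integrals from $0$ to the positive root of $p$.

\subsection*{Expansion of $m$}
With $r=\phi+\frac53b$ we have $p=\tilde\lambda-\frac25r^3-\frac23b^2r$, where $\tilde\lambda=\lambda+O(b^3)$. Define, with integration up to the positive root,
\[
Y(\lambda,\mu)=2\int_0\big(\lambda-\tfrac25r^3-\mu r\big)^{-1/2}dr=4\,\partial_\lambda\int_0\big(\lambda-\tfrac25r^3-\mu r\big)^{1/2}dr .
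\]
Then $Y(\lambda,0)=\int Q_\lambda=I_1\lambda^{-1/6}$. The second expression gives
\[
\partial_\mu Y(\lambda,0)=-\partial_\lambda\int Q_\lambda^2=-\tfrac16I_2\lambda^{-5/6}.
\]
The part of the integral between $r=0$ and $r=\frac53b$ equals $\frac{10}3b\lambda^{-1/2}+O(b^3)$ and must be removed. Therefore
\begin{equation}\label{mexp}
m(b,\lambda)=I_1\lambda^{-1/6}-\tfrac{10}3b\lambda^{-1/2}-\tfrac19I_2b^2\lambda^{-5/6}+O(b^3).
\end{equation}

\subsection*{Expansion of $n$}
Let $\mathcal A=2\int\phi\,p^{1/2}\,d\phi$. Then $\partial_\lambda\mathcal A=\frac12n$. By the integral of \eqref{Phi} over $\R$,
\[
\partial_b\mathcal A=-\int(6b^2\Phi^2+4b\Phi^3+\Phi^4)\,dx=-(\lambda-4b^3)m .
\]
So $\partial_bn=-2\partial_\lambda((\lambda-4b^3)m)$, and \eqref{mexp} gives
\begin{equation}\label{nexp}
n(b,\lambda)=I_2\lambda^{1/6}-\tfrac53I_1b\lambda^{-1/6}+\tfrac53b^2\lambda^{-1/2}+O(b^3).
\end{equation}

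\subsection*{The curve $\lambda(b)$}
Write $\lambda(b)=1+\lambda_1b+\lambda_2b^2+O(b^3)$ and $m_*=I_1+m_1b+m_2b^2+O(b^3)$. By \eqref{mexp},
\[
m_1=-\tfrac16I_1\lambda_1-\tfrac{10}3,\qquad m_2=-\tfrac16I_1\lambda_2+\tfrac7{72}I_1\lambda_1^2+\tfrac53\lambda_1-\tfrac19I_2 .
\]
By \eqref{adiab}, $n(b,\lambda(b))=I_2-2I_1b-m_1b^2+O(b^3)$. Comparison with \eqref{nexp} gives
\[
\tfrac16I_2\lambda_1-\tfrac53I_1=-2I_1,\qquad\tfrac16I_2\lambda_2-\tfrac5{72}I_2\lambda_1^2+\tfrac5{18}I_1\lambda_1+\tfrac53=-m_1 .
\]
Solving in turn, we find
\[
\lambda_1=-\frac{2I_1}{I_2},\qquad m_1=\frac{I_1^2}{3I_2}-\frac{10}3,\qquad\lambda_2=\frac{3I_1^2}{I_2^2}+\frac{10}{I_2},
\]
and finally
\[
m_2=-\frac{I_1^3}{9I_2^2}-\frac{5I_1}{I_2}-\frac{I_2}9=-d .
\]

\section{Proof of Lemma \ref{energy}}\label{appB}
Put $r(t,x)=u(t,x+\rho(t))-V(t,x)$, where $\rho$ is chosen so that $(r,Q'(\cdot-X))=0$. This is possible as long as $\norm{r}_{H^1}$ is small. At $t_0$ we have $|\rho|+\norm{r}_{H^1}\lesssim\delta(t_0)$. Write $D=\partial_t+\dot X\partial_x$ and $N=\cN(V)$, and define
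\begin{align*}
\mathcal K&=-r_{xx}+\dot Xr-(V+r)^4+V^4,\\
\Gamma&=(V+r)^4-V^4-4V^3r,\\
\mathcal F&=\int\Big[\tfrac12r_x^2+\tfrac12\dot Xr^2-\tfrac15(V+r)^5+\tfrac15V^5+V^4r\Big]dx .
\end{align*}
The equation for $r$ is
\[
Dr=\partial_x\mathcal K+\dot\rho\,\partial_x(V+r)-N .
\]
Pairing it with $Q'(\cdot-X)$ gives $|\dot\rho|\lesssim\norm{r}_{H^1}+e$.

Integration by parts gives
\[
(\mathcal K,r_x)=(V_x,\Gamma),\qquad(\mathcal K,V_x)=(r,DV-N)-(V_x,\Gamma).
\]
Hence
\begin{align*}
\dot{\mathcal F}&=(\mathcal K,Dr)-(DV,\Gamma)+\tfrac12\ddot X\norm{r}_{L^2}^2\\
&=\dot\rho\,(r,DV-N)-(\mathcal K,N)-(DV,\Gamma)+\tfrac12\ddot X\norm{r}_{L^2}^2,
\end{align*}
and so $|\dot{\mathcal F}|\lesssim\nu\norm{r}_{H^1}^2+e\norm{r}_{H^1}$.

Next let
\[
\mu=\tfrac12\big(\norm{u}_{L^2}^2-\norm{V}_{L^2}^2\big)=(V,r)+\tfrac12\norm{r}_{L^2}^2 .
\]
Then $|\dot\mu|=|(V,N)|\lesssim e$, and
\[
|(r,Q(\cdot-X))|\le|\mu|+(\theta_1+\norm{r}_{L^2})\norm{r}_{L^2}.
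\]
The functional $\mathcal F$ differs from the quadratic form of $\frac12L$, centered at $X$, by $O((\theta_1+\norm{r}_{H^1})\norm{r}_{H^1}^2)$. By \eqref{coer}, for a large constant $C_0$, the quantity $\mathcal G=\mathcal F+C_0\mu^2$ is comparable to $\norm{r}_{H^1}^2$. It satisfies
\[
|\dot{\mathcal G}|\lesssim\nu\,\mathcal G+e\,\mathcal G^{1/2}.
\]
Gronwall's lemma and a continuity argument give $\norm{r(t)}_{H^1}\lesssim\delta(t)$ on $[t_0,t_1]$. Then $|\rho(t)|\lesssim\delta(t)+\int_{t_0}^t\delta$. Finally, $\norm{u-V}_{H^1}\le\norm{r}_{H^1}+|\rho|\norm{V}_{H^2}$. \qed

\begin{thebibliography}{99}
\bibitem{CM} G. Chen and A. Moutinho, \emph{Asymptotic stability of multi-solitons for the one-dimensional $L^2$-supercritical nonlinear Schr\"odinger equation}, arXiv preprint, September 2025.
\bibitem{Kato} T. Kato, \emph{On the Cauchy problem for the (generalized) Korteweg--de Vries equation}, Studies in Applied Mathematics, Adv. Math. Suppl. Stud. 8 (1983), 93--128.
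\bibitem{KN} D. J. Kaup and A. C. Newell, \emph{Solitons as particles, oscillators, and in slowly changing media: a singular perturbation theory}, Proc. Roy. Soc. London Ser. A 361 (1978), 413--446.
\bibitem{KPV} C. E. Kenig, G. Ponce and L. Vega, \emph{Well-posedness and scattering results for the generalized Korteweg--de Vries equation via the contraction principle}, Comm. Pure Appl. Math. 46 (1993), 527--620.
\bibitem{KM} H. Koch and J. L. Marzuola, \emph{Small data scattering and soliton stability in $\dot H^{-1/6}$ for the quartic KdV equation}, Anal. PDE 5 (2012), 145--198.
\bibitem{Ma05} Y. Martel, \emph{Asymptotic $N$-soliton-like solutions of the subcritical and critical generalized Korteweg--de Vries equations}, Amer. J. Math. 127 (2005), 1103--1140.
\bibitem{Ma06} Y. Martel, \emph{Linear problems related to asymptotic stability of solitons of the generalized KdV equations}, SIAM J. Math. Anal. 38 (2006), 759--781.
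\bibitem{MM01} Y. Martel and F. Merle, \emph{Asymptotic stability of solitons for subcritical generalized KdV equations}, Arch. Ration. Mech. Anal. 157 (2001), 219--254.
\bibitem{MM09} Y. Martel and F. Merle, \emph{Stability of two soliton collision for nonintegrable gKdV equations}, Comm. Math. Phys. 286 (2009), 39--79.
\bibitem{MM11} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. (2) 174 (2011), 757--857.
\bibitem{MM11b} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. 183 (2011), 563--648.
\bibitem{MMT} Y. Martel, F. Merle and T.-P. Tsai, \emph{Stability and asymptotic stability in the energy space of the sum of $N$ solitons for subcritical gKdV equations}, Comm. Math. Phys. 231 (2002), 347--373.
\bibitem{Mi03} T. Mizumachi, \emph{Weak interaction between solitary waves of the generalized KdV equations}, SIAM J. Math. Anal. 35 (2003), 1042--1080.
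\bibitem{Mi09} T. Mizumachi, \emph{Asymptotic stability of lattice solitons in the energy space}, Comm. Math. Phys. 288 (2009), 125--144.
\bibitem{Mu} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. IMRN (2010), 1624--1719.
\bibitem{PW} R. L. Pego and M. I. Weinstein, \emph{Asymptotic stability of solitary waves}, Comm. Math. Phys. 164 (1994), 305--349.
\bibitem{Tao} T. Tao, \emph{Scattering for the quartic generalised Korteweg--de Vries equation}, J. Differential Equations 232 (2007), 623--651.
\bibitem{We} M. I. Weinstein, \emph{Lyapunov stability of ground states of nonlinear dispersive evolution equations}, Comm. Pure Appl. Math. 39 (1986), 51--67.
\end{thebibliography}
\end{document}
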